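\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\g}{\mathfrak g}
\newcommand{\gk}{\mathfrak k}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
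\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Restrictions of Hecke--Maass Forms to Algebraic Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact congruence locally symmetric space, $\psi$ a Hecke--Maass form on $X$ with regular spectral parameter, and $Y$ a compact piece of a real algebraic submanifold. We prove that the $L^2$ norm of $\psi$ restricted to $Y$ is $\ll B^{1-\delta}$, where $B$ is the optimal local bound. The same holds in $L^p$ for every $p \ge 2$ if the codimension of $Y$ is at least the rank of $X$. There is no hypothesis on the type of the group or on the Hecke eigenvalues. The proof rests on a polynomial bound for the mass of a Hecke eigenfunction near an arbitrary subvariety.
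\end{abstract}

\maketitle

\section{Introduction}

Let $\psi$ be an $L^2$-normalised Laplace eigenfunction of frequency $t$ on a compact Riemannian manifold of dimension $n$. One way to measure the concentration of $\psi$ is to restrict it to a submanifold $Y$ of dimension $m < n$. Burq, G\'erard and Tzvetkov \cite{BGT} proved that
\begin{equation}
\label{BGT}
\| \psi \|_{L^p(Y)} \ll t^{\kappa(m,p)}, \qquad \kappa(m,p) = \max \Big\{ \frac{n-1}{2} - \frac{m}{p}, \; \frac{n-1}{4} - \frac{m-1}{2p} \Big\}
\end{equation}
for $2 \le p \le \infty$, up to logarithms at certain endpoints. This estimate is local, in that it only uses the eigenvalue equation near $Y$, and it is attained on the round sphere.

On an arithmetic manifold one may also use the Hecke operators. Iwaniec and Sarnak \cite{IS} did so to save a power in the sup norm on arithmetic surfaces. Marshall \cite{Ma1} brought their amplification method to the restriction problem, lowering the exponent for the $L^2$ norm on a geodesic from $1/4$ to $3/14$, and proposed extending the method to other groups. This has been done one pair at a time: for maximal flats in $SL_3$ by Marshall \cite{Ma2}, and for totally geodesic surfaces in hyperbolic 3-manifolds by Hou \cite{Ho1}. See \cite{Ho1, Ho2, HH} for the related problem of geodesic tubes. Even when $Y$ is a point, the general results of \cite{BM, Ma3} require a quasi-split group.

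The obstacle is that many Hecke translates of $Y$ may coincide, because $Y$ is stabilised by a large rational subgroup. The usual amplifiers cope with this only when the subgroup is weakly small in the sense of \cite{Ma3}. That condition fails, for instance, for a totally geodesic hypersurface in a hyperbolic manifold of large dimension. In this paper we amplify in the presence of an arbitrary subgroup, and obtain a restriction theorem for all groups at once.\\

Let $\bG$ be a connected adjoint semisimple group that is anisotropic over $\Q$, and suppose that $G = \bG(\R)^0$ is not compact. Groups over number fields are included by restriction of scalars. Let $K \subset G$ be maximal compact and $K_f \subset \bG(\A_f)$ be compact open, and put
\[
S = G/K, \qquad X = \bG(\Q) \backslash \bG(\A) / K K_f.
\]
Let $r$ be the rank of $S$, and $d = \dim S - r$. A Hecke--Maass form is an $L^2$-normalised function $\psi$ on $X$ that is an eigenfunction of the invariant differential operators, and of the Hecke algebras at all primes beyond a fixed bound. We assume that its spectral parameter $\nu$ lies in a fixed closed cone $\cC \subset \ga^*$ whose nonzero elements are regular, and that $t = \| \nu \| \ge 1$. In rank one this only excludes small eigenvalues. For $x \in \bG(\A)$ we define a function on $S$ by $\psi_x(gK) = \psi(xg)$.

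By an \emph{algebraic patch} we mean a compact semialgebraic subset $Y$, with nonempty interior, of a smooth semialgebraic submanifold $\widetilde Y \subset S$. For example, $\widetilde Y$ may be an orbit of a real algebraic subgroup, such as a maximal flat, or any totally geodesic submanifold when $r = 1$. We do not require $\widetilde Y$ to be rational, or to have closed image in $X$. Fix an open ball $U \supset Y$, and define the local bound by
\[
B_p(Y,\nu) = \sup_u \| u \|_{L^p(Y)} / \| u \|_{L^2(U)},
\]
where $u$ runs over all nonzero joint eigenfunctions on $S$ with parameter $\nu$. This is the best estimate that follows from the differential equations alone. Our main result shows that Hecke--Maass forms beat it by a power.

\begin{theorem}
\label{main}
Let $Y$ be an algebraic patch. Suppose that $p = 2$, or that $2 \le p \le \infty$ and $Y$ has codimension at least $r$. There is $\delta > 0$ such that
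\[
\| \psi_x \|_{L^p(Y)} \ll B_p(Y,\nu)^{1-\delta}
\]
for all Hecke--Maass forms $\psi$ with $\nu \in \cC$, uniformly in $x \in \bG(\A)$.
\end{theorem}

The proof does not need the value of $B_p(Y,\nu)$, which depends on how flats are tangent to $Y$. The condition on the codimension holds for all maximal flats, and by \cite{BO} for all proper totally geodesic submanifolds when $S$ is irreducible. In rank one it holds for every proper submanifold, so every case of \eqref{BGT} is improved.

\begin{cor}
\label{rankone}
Suppose that $S$ has rank one and dimension $n$. For every algebraic patch $Y$ of dimension $m < n$ and every $2 \le p \le \infty$, there is $\delta > 0$ such that $\| \psi_x \|_{L^p(Y)} \ll t^{\kappa(m,p) - \delta}$.
\end{cor}

The arithmetic content of Theorem \ref{main} is the following statement, which involves no differential equation.

\begin{theorem}
\label{mass}
Let $\Omega \subset \bG(\R)$ be compact, let $D \ge 1$, and fix a norm on the space of real polynomial functions of degree at most $D$ on $\bG$. There is $c > 0$ such that
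\[
\int_{\{ g \in \Omega \, : \, |f(g)| \le \epsilon \}} |\Psi(xg)|^2 dg \ll \epsilon^c
\]
for every $L^2$-normalised Hecke eigenfunction $\Psi$ on $\bG(\Q) \backslash \bG(\A) / K_f$, every such polynomial $f$ of norm one, every $x \in \bG(\A)$, and every $\epsilon > 0$.
\end{theorem}

Theorem \ref{mass} also applies to holomorphic forms, where the local bound comes from the Bergman kernel.

\begin{cor}
\label{holo}
Suppose that $S$ is Hermitian of complex dimension $n$. Let $Y$ be an algebraic patch of real dimension $m < 2n$, and let $2 \le p \le \infty$. There is $\delta > 0$ such that every $L^2$-normalised holomorphic $k$-canonical Hecke eigenform $F$ on $X$ satisfies $\| F_x \|_{L^p(Y)} \ll k^{n/2 - m/2p - \delta}$.
\end{cor}

\begin{remark}
Our exponents are small and we have not computed them, so in the cases treated in \cite{Ho1, Ma1, Ma2} we claim no numerical improvement. One cannot take $\delta$ close to $1$ in general, because of the forms with power growth found by Rudnick and Sarnak \cite{RS}. We do not treat singular spectral parameters, non-algebraic $Y$, or $p > 2$ in codimension less than $r$.
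\end{remark}

The use of Hecke translates to bound the mass of a thin set goes back to \cite{RS} and to Bourgain and Lindenstrauss \cite{BL}. We follow Silberman and Venkatesh \cite{SV} and Marshall \cite{Ma3} in trapping the Hecke returns in a rational subalgebra or subgroup $\bH$. Shem-Tov and Silberman \cite{SS} used an induction on dimension to show that arithmetic quantum limits give no mass to subvarieties with small stabilisers; see \cite{dFS} for a large stabiliser in the case of certain lifts to hyperbolic 4-manifolds. We run the induction on linear subspaces of a representation, as in Furstenberg's lemma on stationary measures.

The main new step is the treatment of $\bH$. We do not try to count the returns in $\bH$. Instead, we decompose $\Psi$ under the Hecke operators of $\bH$, and on each component we subtract the exact contribution of the returns from the amplifier. Proposition \ref{local} shows that enough of the amplifier always survives. Its proof uses the unitarity of the representations of $\bH$, through the fundamental parallelepiped bound.

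\section{Notation}
\label{notation}

We regard $\bG$ as a subgroup of $SL(\g)$, which gives a meaning to polynomials and semialgebraic sets in $\bG(\R)$. We embed $S$ in $\End(\g_\R)$ by $gK \mapsto g \theta(g)^{-1}$, where $\theta$ is the Cartan involution.

The letter $q$ denotes a prime, and $G_q = \bG(\Q_q)$. Fix a lattice in $\g$. Choose $q_0$ so that for $q > q_0$ the stabiliser $K_q \subset G_q$ of this lattice is hyperspecial and is a direct factor of $K_f$. Let $\cH_q$ be the algebra of compactly supported $K_q$-biinvariant functions on $G_q$, acting by right translation, with involution $T^*(g) = \overline{T(g^{-1})}$. A Hecke eigenfunction is an eigenfunction of $\cH_q$ for all $q > q_0$. We are free to enlarge $q_0$.

Let $G = NAK$ be an Iwasawa decomposition, so that $\dim N = d$, and let $M$ be the centraliser of $A$ in $K$. Let $o \in S$ be the base point, and write $y \in S$ as $y = n(y) \exp(A(y)) o$. For $\xi = kM \in K/M$ put $A(y,\xi) = A(k^{-1}y)$, and let $\xi_0 = M$. For $\nu \in \ga^*$, the unitary principal series on $L^2(K/M)$ and the Poisson transform are
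\[
\pi_\nu(g) F(\xi) = e^{(\rho - i\nu) A(go,\xi)} F(g^{-1}\xi), \qquad \cP_\nu F(y) = \int_{K/M} e^{(\rho + i\nu) A(y,\xi)} F(\xi) d\xi;
\]
see \cite{He}. Thus $\cP_\nu F(go) = \langle F, \pi_\nu(g) 1 \rangle$ is a joint eigenfunction with parameter $\nu$, and $\cP_\nu (\pi_\nu(g)F)(y) = \cP_\nu F(g^{-1}y)$.

We use $C$ and $c$ for large and small positive constants that may change from line to line. These and all implied constants may depend on $\bG$, $K_f$, $q_0$, and the data $Y$, $U$, $p$, $\cC$, $\Omega$, $D$, but never on the eigenfunction. We write $a \asymp b$ for $a \ll b \ll a$.

\section{Bounds for restriction norms}
\label{restriction}

In this section we deduce Theorem \ref{main} from Theorem \ref{mass}. The example $u(y) = e^{(\rho + i\nu)A(y)}$ and elliptic regularity show that
\begin{equation}
\label{Bsize}
1 \ll B_p(Y,\nu) \ll t^C.
\end{equation}
We may therefore assume that $t$ is large.

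We shall write $\psi$ as a superposition of beams along the flats $gAo$, and sort the flats according to how they meet $Y$. Let $\Omega \subset G$ be a compact semialgebraic set containing all $g$ with $\dist(go, Y) \le 1$. Define $n_g : \widetilde Y \to N$ by $n_g(y) = n(g^{-1}y)$, and for $g \in \Omega$ put
\[
\tau(g) = \min_{y \in Y} \big( \| n_g(y) - 1 \| + \| \wedge^d Dn_g(y) \| \big).
\]
Then $\tau(g) = 0$ exactly when $gAo$ meets $\widetilde Y$ non-transversally at a point of $Y$. If $\dim Y < d$, the second term is zero.

\begin{lemma}
\label{tangent}
For every normalised Hecke eigenfunction $\Psi$ and every $x \in \bG(\A)$, we have $\int_{\tau \le \epsilon} |\Psi(xg)|^2 dg \ll \epsilon^c$.
\end{lemma}

\begin{proof}
The map $(g,y) \mapsto n_g(y)$ is a submersion, so by Sard's theorem $1$ is a regular value of $n_g$ for almost every $g$. The zero set of $\tau$ is therefore a semialgebraic set of measure zero, and is contained in the zero set of a nonzero polynomial $f$ on $\bG$. As $\tau$ is continuous and semialgebraic, \L ojasiewicz's inequality \cite[Cor.~2.6.7]{BCR} gives $|f|^C \ll \tau$ on $\Omega$. Now apply Theorem \ref{mass}.
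\end{proof}

The next two propositions are proved in Section \ref{oscillatory}. We write $\Psi_x(g) = \Psi(xg)$.

\begin{prop}
\label{beams}
There are a normalised Hecke eigenfunction $\Psi$ and a function $w$ on $S$, supported in the unit ball about $o$, such that the operator
\[
\cT f(y) = \int_G f(g) w(g^{-1}y) dg
\]
has the following properties.
\begin{enumerate}[(a)]
\item $\psi_x = \cT \Psi_x$ for all $x$.
\item $w(y) \ll_j t^{-j}$ for all $j$, if $\| n(y) - 1 \| \ge t^{-1/3}$.
\item $\| \cT f \|_{L^p(Y)} \ll B_p(Y,\nu) \| f \|_2$ for all $f \in L^2(\Omega)$.
\end{enumerate}
\end{prop}

\begin{prop}
\label{transversal}
If $t^{-1/4} \le \epsilon \le 1$ and $f \in L^2(\Omega)$ is supported where $\tau \ge \epsilon$, then $\| \cT f \|_{L^2(Y)} \ll \epsilon^{-C} \| f \|_2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Put $B = B_p(Y,\nu)$. Let $f_1$ and $f_2$ be the restrictions of $\Psi_x$ to $\{ \tau < \epsilon \}$ and $\{ \tau \ge \epsilon \}$, so that $\psi_x = \cT f_1 + \cT f_2$ on $Y$ and $\| f_2 \|_2 \ll 1$. Lemma \ref{tangent} and Proposition \ref{beams}(c) give
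\begin{equation}
\label{f1}
\| \cT f_1 \|_{L^p(Y)} \ll B \epsilon^c.
\end{equation}
If $p = 2$, Proposition \ref{transversal} then gives $\| \psi_x \|_{L^2(Y)} \ll B \epsilon^c + \epsilon^{-C}$. We take $\epsilon$ to be a small negative power of $1 + B$, which is allowed by \eqref{Bsize}, and the theorem follows.

Now let $p > 2$ and $\dim Y \le d$. Put $\eta = t^{-1/4}$, and assume that $\epsilon \ge t^{-1/8}$. Let $\{ y_i \}$ be a maximal $\eta$-separated subset of $Y$, and define
\[
Z_i = \{ g \in \Omega : \| n_g(y_i) - 1 \| \le C\eta \}, \qquad a_i = \| f_2 1_{Z_i} \|_2^2.
\]
By Proposition \ref{beams}(b), $\cT f_2$ agrees with $\cT(f_2 1_{Z_i})$ within distance $\eta$ of $y_i$, up to an error smaller than any power of $t$. Lemma \ref{tangent}, applied to the patch $\{ o \}$ and translates of $x$, gives $a_i \ll \eta^c$.

If $g \in Z_i$ and $\tau(g) \ge \epsilon$, then $\| \wedge^d Dn_g(y_i) \| \ge \epsilon/2$. In that case $\dim Y = d$, and $\| n_g(y) - n_g(y') \| \gg \epsilon \dist(y,y')$ on the ball of radius $c\epsilon$ about $y_i$ in $\widetilde Y$. This ball therefore contains $O(\epsilon^{-d})$ points $y_j$ with $g \in Z_j$. It follows that $g$ lies in $O(\epsilon^{-2d})$ of the sets $Z_j$, and so $\sum a_i \ll \epsilon^{-2d}$. Proposition \ref{beams}(c) now gives
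\[
\| \cT f_2 \|_{L^p(Y)} \ll B \Big( \sum_i a_i^{p/2} \Big)^{1/p} + t^{-1} \ll B \epsilon^{-2d/p} \eta^{c(1/2 - 1/p)},
\]
with the usual modification if $p = \infty$. If we take $\epsilon$ to be a small negative power of $t$ and use \eqref{f1}, we obtain $\| \psi_x \|_{L^p(Y)} \ll B t^{-c}$. This suffices by \eqref{Bsize}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rankone}]
If $u$ is an eigenfunction on $S$ and $b \in C^\infty_0(U)$ equals $1$ near $Y$, then $\| (\Delta - t^2)(bu) \|_2 \ll t \| u \|_{L^2(U)}$. The bound \eqref{BGT} holds for such quasimodes \cite{BGT, Ta}, so $B_p(Y,\nu) \ll t^{\kappa(m,p)} \log 2t$. As $\kappa(m,p) > 0$, the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holo}]
The Hermitian metric on the $k$-th power of the canonical bundle is constant up to a bounded factor on balls of radius $k^{-1/2}$, in a suitable holomorphic frame. The mean value inequality therefore gives $|F_x(y)|^2 \ll k^n \int_{B(y,k^{-1/2})} |F_x|^2$. The form $F$ lifts to a Hecke eigenfunction on $\bG(\Q) \backslash \bG(\A) / K_f$. By Theorem \ref{mass}, its mass within $k^{-1/2}$ of $Y$ is $\ll k^{-c}$. Hence $\| F_x \|_{L^\infty(Y)}^2 \ll k^{n-c}$ and $\| F_x \|^2_{L^2(Y)} \ll k^{n - m/2 - c}$, and we interpolate.
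\end{proof}

\section{Amplification along a subgroup}
\label{amplification}

Let $\bH$ be a proper connected $\Q$-subgroup of $\bG$. As $\bG$ is anisotropic, $\bH$ is reductive and anisotropic, and $\bH(\Q) \backslash \bH(\A)$ is compact. We shall show that the mass of a Hecke eigenfunction on a union of $\bH(\A)$-orbits forces a comparable mass off that union, at each of many primes.

Call $q > q_0$ \emph{good} for $\bH$ if the inclusion $\bH \subset \bG$ over $\Q_q$ extends to a closed embedding of split reductive group schemes over $\Z_q$, with split maximal tori $\bT_H \subset \bT$, where the model of $\bG$ has $K_q$ as its group of integral points. Then $K_H = H_q \cap K_q$ is hyperspecial in $H_q = \bH(\Q_q)$. The \emph{type} of $q$ consists of the two root data and the inclusion $X_*(\bT_H) \subset X_*(\bT)$.

For dominant $\lambda \in X_*(\bT)$, define the normalised Hecke operator
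\[
T_\lambda = q^{-\rho(\lambda)} 1_{K_q \lambda(q) K_q},
\]
where $\rho$ is now half the sum of the positive roots of $\bT$. If $\sigma$ is an irreducible unitary $K_H$-spherical representation of $H_q$ with spherical function $\varphi_\sigma$, define
\[
\ell_\sigma(T) = \int_{H_q} T(h) \varphi_\sigma(h) dh \qquad (T \in \cH_q),
\]
where $K_H$ has volume one. This is the contribution of the returns in $\bH$. We have $\ell_\sigma(T^*T) \ge 0$, because $T^*T$ and $\varphi_\sigma$ are both positive definite on $H_q$. The following proposition is proved in Section \ref{localsection}.

\begin{prop}
\label{local}
For each type there are a finite set $\Lambda \ni 0$ of dominant cocharacters, and constants $c, q_1 > 0$, with the following property. Let $q > q_1$ be a good prime of that type, let $\chi$ be a character of $\cH_q$ with $\chi(T^*) = \overline{\chi(T)}$, and let $\sigma$ be as above. Then some $\lambda \in \Lambda$ satisfies
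\begin{equation}
\label{separation}
| \chi(T_\lambda) - \ell_\sigma(T_\lambda) | > c \, \ell_\sigma(T_\lambda^* T_\lambda)^{1/2}.
\end{equation}
\end{prop}

Put $\cK_q = \bigcup_{\lambda \in \Lambda} K_q \lambda(q) K_q$.

\begin{prop}
\label{escape}
Let $q > q_1$ be good, and let $E = E^q \times K_q \subset \bG(\A)$ be compact. Put $\cE = \bH(\A) E$ and $\cE_q = \cE \cK_q \setminus \cE$. Every Hecke eigenfunction $\Psi$ satisfies
\[
\int_{\bH(\Q) \backslash \cE} |\Psi|^2 \ll \int_{\bH(\Q) \backslash \cE_q} |\Psi|^2,
\]
where the implied constant depends only on the type of $q$.
\end{prop}

\begin{proof}
The algebra $\cH_q$ acts on the space $\cL$ of right $K_q$-invariant $L^2$ functions on $\bH(\Q) \backslash \cE G_q$. Let $\Pi$ be the projection onto the functions supported in $\cE$. We have $\cE = \cE^q \times H_q K_q$ and $H_q K_q / K_q = H_q / K_H$. Therefore $\Pi \cL$ is the space of $K_H$-fixed vectors in the unitary representation of $H_q$ on $L^2(\bH(\Q) \backslash (\cE^q \times H_q))$, and $\Pi T \Pi$ is the action of $T|_{H_q}$. If we decompose $\Pi \cL$ spectrally under the Hecke algebra of $H_q$, then $\Pi T \Pi$ becomes multiplication by $\ell_\sigma(T)$, with $\sigma$ unitary and spherical.

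Partition the spectrum into Borel sets indexed by $\lambda \in \Lambda$, so that \eqref{separation} holds on the set indexed by $\lambda$. Let $\Pi = \sum \Pi_\lambda$ be the corresponding projections. The functions $\Psi_0 = \Psi 1_\cE$ and $\Psi_1 = \Psi 1_{\cE_q}$ lie in $\cL$, as their supports are relatively compact modulo $\bH(\Q)$. If $\chi$ is the Hecke character of $\Psi$, the eigenvalue equation on $\cE$ reads
\[
\chi(T_\lambda) \Psi_0 = \Pi T_\lambda \Psi_0 + \Pi T_\lambda \Psi_1.
\]
Hence $\Pi_\lambda \Psi_0 = D_\lambda \Psi_1$, where $D_\lambda = (\chi(T_\lambda) - \ell_\sigma(T_\lambda))^{-1} \Pi_\lambda T_\lambda$. The operator $D_\lambda D_\lambda^*$ is multiplication by $|\chi(T_\lambda) - \ell_\sigma(T_\lambda)|^{-2} \ell_\sigma(T_\lambda T_\lambda^*) \le c^{-2}$ on $\Pi_\lambda \cL$, so $\| D_\lambda \| \le c^{-1}$. (To justify the division, first restrict to the part of the spectrum where the denominator exceeds $1/n$ in modulus.) Summing over $\lambda$ gives $\| \Psi_0 \|^2 \le |\Lambda| c^{-2} \| \Psi_1 \|^2$.
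\end{proof}

We next find good primes. Fix a faithful rational representation $\bG \subset GL(V)$, with a lattice in $V$ and a Euclidean norm on $V_\R$. The \emph{height} of a rational subspace of $\End(V)$ is the covolume of its integer points. Equivalently, it is the product over all places of the norms of a Pl\"ucker vector. A subspace of height at most $R$ has an integral basis of norm $O(R)$, by Minkowski's theorem, and so there are $O(R^C)$ such subspaces.

If $\cA \subset \End(V)$ is a unital $\Q$-subalgebra, then $\bG \cap \cA$ is an algebraic subgroup. It has $O(1)$ components, by B\'ezout's theorem.

\begin{lemma}
\label{primes}
There is a finite set of types, depending only on $\bG$ and $V$, with the following property. If $L$ is large and $\cA$ has height at most $L$, then $[L, L^C]$ contains at least $L$ primes that are good for $\bH = (\bG \cap \cA)^0$ and have one of these types.
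\end{lemma}

\begin{proof}
We first show that the groups $\bH$ lie in finitely many conjugacy classes over $\overline{\Q}$. This is true of their derived groups \cite{Ri}, so we may fix the derived group $\bH'$. After conjugating, the connected centre of $\bH$ lies in a fixed maximal torus $\bT_1$ of the centraliser of $\bH'$, and then equals $(\bT_1 \cap \cA)^0$. This is determined by the intersection of $\cA$ with the linear span of $\bT_1$. The span is isomorphic to $\overline{\Q}^{\,j}$ for some $j$, and has finitely many unital subalgebras, which proves the claim.

Choose representatives $\bH_1, \ldots, \bH_s$. Choose a number field $F_0$ over which they and $\bG$ are defined and split, with nested split maximal tori. By spreading out, each $\bH_i$ satisfies the definition of goodness at any large $q$, with respect to any embedding $F_0 \to \Q_q$. This gives the finite set of types.

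Suppose that $\bH$ is conjugate to $\bH_i$. The elements $g$ with $g \bH_i g^{-1} = \bH$ are the solutions of $\Ad(g) \operatorname{Lie}(\bH_i) \subset \cA$. These are equations of bounded degree over $F_0$, whose coefficients have multiplicative height at most $L^C$. Setting suitable coordinates equal to bounded integers produces an isolated solution $g$. By the arithmetic B\'ezout inequality \cite{KPS}, it has degree $O(1)$ and height at most $L^C$. We may therefore write $F_0(g) = \Q(\vartheta)$, where $\vartheta$ is an algebraic integer of degree $n \ll 1$ whose conjugates are at most $L^C$ in modulus. Let $f$ be its minimal polynomial. Suppose that $q$ is large, divides a value of $f$, and divides neither the discriminant of $f$ nor the denominator of $g$. Then $F_0(g)$ embeds in $\Q_q$ and $g \in K_q$, so $q$ is good for $\bH$. The last two conditions exclude $O(\log L)$ primes.

It remains to count the prime divisors of values of $f$, which we do by Chebyshev's method. Let $Z = L^C$ be an integer, with $C$ large, and let $\cR$ be the set of primes dividing $\prod_{Z < a \le 2Z} f(a)$. We have $(Z/2)^n \le |f(a)| \le (3Z)^n$ in this range. For a root $\vartheta' \in \overline{\Q}_q$ of $f$, choose $a_0$ maximising $v_q(a - \vartheta')$. Then $v_q(a - \vartheta') \le v_q(a - a_0)$ for the other $a$, and these terms sum to at most $Z/(q-1)$. It follows that
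\[
nZ \log(Z/2) \le nZ \sum_{q \in \cR} \frac{\log q}{q-1} + n^2 |\cR| \log 3Z.
\]
If $|\cR| \le Z^{1/2}$, the sum is at most $(1/2 + o(1)) \log Z$, which is a contradiction. Thus $|\cR| > Z^{1/2}$, and all these primes are at most $(3Z)^n$. Discarding those below $L$ and the excluded ones proves the lemma.
\end{proof}

\section{Estimation of Hecke returns}
\label{returns}

We now prove Theorem \ref{mass}. Let $V$ be the dual of the space of polynomial functions of degree at most $D$ on $\bG$, and let $v_0 \in V$ be evaluation at the identity. Left translation gives a faithful representation $\bG \subset GL(V)$ in which $g v_0$ is evaluation at $g$. These vectors span $V$. Let $\cA_G \subset \End(V)$ be the linear span of $\bG$.

Enlarge $\Omega$, and choose a compact right $K_f$-invariant set $\Omega_f \subset \bG(\A_f)$, so that $\cF = \Omega \times \Omega_f$ maps onto $\bG(\Q) \backslash \bG(\A)$. The fibres of this map are bounded. We may assume that $\Omega_f$ has $K_q$ as a direct factor for every $q > q_0$. For a subspace $W \subset V_\R$, put
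\[
E(W,\epsilon) = \{ g \in \Omega : \dist(g v_0, W) \le \epsilon \} \times \Omega_f, \qquad \mu(W,\epsilon) = \int_{E(W,\epsilon)} |\Psi|^2.
\]
Let $\mu_k(\epsilon)$ be the supremum of $\mu(W,\epsilon)$ over $W$ of dimension $k$. A polynomial $f$ is a linear form on $V_\R$, and in Theorem \ref{mass} we may take $x$ in a fixed compact set. After enlarging $\Omega$ again, it therefore suffices to prove that
\begin{equation}
\label{goal}
\mu_k(\epsilon) \ll \epsilon^c \qquad (k < \dim V).
\end{equation}

Say that a rational subspace $\cB \subset \End(V)$ \emph{$\epsilon$-preserves} $W$ if $\dist(bv, W) \le \epsilon \| b \| \| v \|$ for all $b \in \cB_\R$ and $v \in W$.

\begin{lemma}
\label{generate}
Suppose that $\cB_1$ and $\cB_2$ have height at most $R$, where $R \ge 2$, and $\epsilon$-preserve $W$. Then the unital algebra they generate has height at most $R^C$ and $R^C \epsilon$-preserves $W$.
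\end{lemma}

\begin{proof}
The algebra has a basis consisting of words of bounded length in small integral bases of the $\cB_i$, which bounds its height. If $P$ is the orthogonal projection onto $W$, the seminorm $|b|_W = \| (1-P) b P \|$ satisfies $|bb'|_W \le |b|_W \| b' \| + \| b \| |b'|_W$. Each word therefore has seminorm at most $R^C \epsilon$. By Cramer's rule, an element of norm one is a combination of these words with coefficients at most $R^C$.
\end{proof}

Let $\mu_{k,j}(R,\epsilon)$ be the supremum of $\mu(W,\epsilon)$ over those $W$ of dimension $k$ that are $\epsilon$-preserved by a unital subalgebra of $\cA_G$ of dimension at least $j$ and height at most $R$. The next proposition says that an unexpected Hecke return either shrinks $W$ or enlarges this algebra.

\begin{prop}
\label{induction}
If $1 \le k < \dim V$, $1 \le j < \dim \cA_G$, $0 < \epsilon \le 1$, and $L \ge R \ge 2$, then
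\[
\mu_{k,j}(R,\epsilon) \ll L^{-1} + L^C \mu_{k-1}(L^C \epsilon^{1/2}) + L^C \mu_{k,j+1}(L^C, L^C \epsilon^{1/2}).
\]
\end{prop}

\begin{proof}
We may assume that $L$ is large. Let $W$ be $\epsilon$-preserved by $\cA$, where we may assume that $\dim \cA = j$. Then $\widetilde{\bH} = \bG \cap \cA$ is a proper subgroup. Let $\bH$ be its identity component. We apply Proposition \ref{escape} to $E = E(W,\epsilon)$ at each of the primes supplied by Lemma \ref{primes}. The sets $\cE_q$ are disjoint, because the elements of $\cE_{q'}$ have their $q$-component in $H_q K_q$ exactly when $q' \ne q$. Let $\cU$ be their union. Summing over $q$ and unfolding gives
\begin{equation}
\label{unfold}
L \mu(W,\epsilon) \ll \int_{\bH(\Q) \backslash \cU} |\Psi|^2 \le \int_\cF m(x) |\Psi(x)|^2 dx,
\end{equation}
where $m(x)$ is the number of $\gamma \in \bH(\Q) \backslash \bG(\Q)$ with $\gamma x \in \cU$.

Let $\cR$ be a set of representatives for the cosets that occur for some $x \in \cF$. If $\gamma \in \cR$ and $\gamma x \in \cU$, write
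\begin{equation}
\label{udef}
\gamma x = hy, \quad h \in \bH(\A), \quad y \in E \cK_q, \qquad \text{and put} \quad u = \gamma^{-1} h = x y^{-1}.
\end{equation}
Then $u_\infty$ lies in a fixed compact set, and $\prod_v \| u_v^{\pm 1} \| \le L^C$. For each $\gamma \in \cR$ fix one such element $u_\gamma$, and put $W_\gamma = u_{\gamma,\infty} W$. For any other choice in \eqref{udef}, $u_{\gamma,\infty}^{-1} u_\infty$ is a bounded element of $\bH(\R) \subset \cA_\R$. As $\cA$ $\epsilon$-preserves $W$, it follows that
\begin{equation}
\label{near}
x \in \cF, \ \gamma x \in \cU \quad \Longrightarrow \quad x \in E(W_\gamma, C\epsilon).
\end{equation}

Left and right multiplication by $\bH$ preserve $\cA$. They fix its Pl\"ucker vector, because $\bH$ has no nontrivial rational characters. For $\gamma_1, \gamma_2 \in \cR$, a Pl\"ucker vector of $\gamma_2^{-1} \cA \gamma_1$ is therefore obtained from that of $\cA$, at every place, by applying $b \mapsto u_{\gamma_2} b u_{\gamma_1}^{-1}$. Hence $\gamma_2^{-1} \cA \gamma_1$ has height at most $L^C$. The same holds for $\gamma^{-1} \cA$, which determines the coset $\widetilde{\bH}(\Q) \gamma$. In particular, $|\cR| \le L^C$.

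The set where $m(x) \le [\widetilde{\bH} : \bH]$ contributes $O(1)$ to \eqref{unfold}. By \eqref{near}, every other $x$ lies in
\begin{equation}
\label{overlap}
E(W_1, C\epsilon) \cap E(W_2, C\epsilon), \qquad W_i = W_{\gamma_i},
\end{equation}
for some $\gamma_1, \gamma_2 \in \cR$ with $\gamma_1 \gamma_2^{-1} \notin \cA$. We bound the mass of this set in two cases.

Suppose first that some unit vector of $W_1$ has distance at least $\epsilon^{1/2}$ from $W_2$. There is then a linear form $l$ of norm one that vanishes on $W_2$ and has norm at least $\epsilon^{1/2}$ on $W_1$. The set \eqref{overlap} is contained in $E(W_1 \cap \ker l, C\epsilon^{1/2})$, and so has mass at most $\mu_{k-1}(C \epsilon^{1/2})$.

Otherwise, as $\dim W_1 = \dim W_2$, every unit vector of $W_2$ is within $\epsilon^{1/2}$ of $W_1$. The real points of $\cB_i = \gamma_i^{-1} \cA \gamma_1$ are $u_{\gamma_i,\infty} \cA_\R u_{\gamma_1,\infty}^{-1}$, so both $\cB_1$ and $\cB_2$ must $C\epsilon^{1/2}$-preserve $W_1$. The element $\gamma_2^{-1} \gamma_1$ lies in $\cB_2$ but not in $\cB_1$, so they generate a subalgebra of $\cA_G$ of dimension greater than $j$. By Lemma \ref{generate}, the set \eqref{overlap} has mass at most $\mu_{k,j+1}(L^C, L^C \epsilon^{1/2})$.

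There are at most $|\cR|^2$ sets \eqref{overlap}, and $m(x) \le |\cR|$. The proposition now follows from \eqref{unfold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
We prove \eqref{goal} by induction on $k$. We have $\mu_0(\epsilon) = 0$ for small $\epsilon$. Given \eqref{goal} for $k-1$, we show by downward induction on $j$ that
\begin{equation}
\label{jbound}
\mu_{k,j}(R,\epsilon) \ll R^C \epsilon^c.
\end{equation}
This is trivial for $\epsilon \gg 1$. If $j = \dim \cA_G$, the left side vanishes for small $\epsilon$. Indeed, a limit of the subspaces $W$ with $E(W,\epsilon)$ nonempty would be $\bG(\R)$-invariant and contain some $g v_0$, and so would be all of $V_\R$. For smaller $j$, Proposition \ref{induction} and the two inductive hypotheses give $\mu_{k,j}(R,\epsilon) \ll L^{-1} + L^{C} \epsilon^{c}$. Taking $L = R \epsilon^{-c/2C}$ proves \eqref{jbound}, with new constants. Every subspace is preserved by the scalars, so the case $j = 1$ gives \eqref{goal}.
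\end{proof}

\section{Restriction of Hecke operators to a subgroup}
\label{localsection}

In this section we prove Proposition \ref{local}. Fix a type. Let $\Delta \subset X_*(\bT)$ be the set of simple coroots and $\cW$ the Weyl group. As $\bG$ is adjoint, $X_*(\bT)$ has a basis of fundamental coweights $\varpi_\alpha$, $\alpha \in \Delta$. We write $\mu \le \lambda$ if $\lambda - \mu$ is a nonnegative real combination of $\Delta$, and $\lambda^* = -w_0 \lambda$, so that $T_\lambda^* = T_{\lambda^*}$. The corresponding objects for $H_q$ carry an index $H$.

A character $\chi$ of $\cH_q$ has a Satake parameter $z$, which is a homomorphism $\lambda \mapsto z^\lambda$ from $X_*(\bT)$ to $\C^\times$. We always take it to be dominant, meaning that $|z^\alpha| \ge 1$ for $\alpha \in \Delta$. The formula of Lusztig and Kato (see \cite[\S 4]{Gr}) implies that
\begin{equation}
\label{Kato}
\chi(T_\lambda) = P_\lambda(z), \qquad P_\lambda = s_\lambda + \sum_{\mu < \lambda} O_\lambda(q^{-1}) s_\mu,
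\end{equation}
where the $s_\mu$ are the Weyl characters of the dual group. In particular,
\begin{equation}
\label{product}
P_\lambda(z) \ll_\lambda |z^\lambda|, \qquad T_\lambda^* T_\lambda = \sum_{\mu \le \lambda + \lambda^*} O_\lambda(1) T_\mu.
\end{equation}
If $\sigma$ has dominant Satake parameter $y$, the Cartan decompositions of $G_q$ and $H_q$ give
\begin{equation}
\label{ellformula}
\ell_\sigma(T_\lambda) = \sum_{\mu \in \cW \lambda \cap X_*(\bT_H)^+} q^{\rho_H(\mu) - \rho(\lambda)} P^H_\mu(y),
\end{equation}
where $X_*(\bT_H)^+$ is the set of cocharacters that are dominant for $H_q$.

\subsection{Two lemmas on Satake parameters}

We shall argue by contradiction, using sequences of parameters with $q \to \infty$. To avoid passing to subsequences repeatedly, we take all limits along a fixed nonprincipal ultrafilter, and interpret $\ll$ and $o(\cdot)$ accordingly. The implied constants may depend on any cocharacters that are held fixed.

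An \emph{exponential polynomial} on a lattice is a finite sum of polynomials multiplied by homomorphisms to $\C^\times$. Along any arithmetic progression it satisfies a linear recurrence with nonzero constant term. If it vanishes on a half-line in the progression, it therefore vanishes on all of it. The first lemma applies to both $G_q$ and $H_q$.

\begin{lemma}
\label{limit}
Given a sequence of dominant parameters $z$ with $q \to \infty$, let $I = \{ \alpha \in \Delta : |z^\alpha| \ll 1 \}$. There is an exponential polynomial $F$ on $X_*(\bT)$ such that $P_\lambda(z)/z^\lambda \to F(\lambda)$ for all dominant $\lambda$. Moreover, for any $\lambda \in X_*(\bT)$,
\begin{enumerate}[(a)]
\item $F(\lambda) = 1$ if $\lambda$ is fixed by the reflections in all $\alpha \in I$;
\item $F(\lambda) = 0$ if the reflection in some $\alpha \in I$ takes $\lambda$ to $\lambda + \alpha$.
\end{enumerate}
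\end{lemma}

\begin{proof}
By \eqref{Kato} we may replace $P_\lambda$ by $s_\lambda$. In terms of the dot action, Weyl's formula is
\[
s_\lambda(z) / z^\lambda = \sum_{w \in \cW} \sgn(w) z^{w \cdot \lambda - \lambda} \Big/ \sum_{w \in \cW} \sgn(w) z^{w \cdot 0}.
\]
This is a polynomial in the variables $x_\alpha = z^{-\alpha}$, $\alpha \in \Delta$, whose limits are nonzero exactly for $\alpha \in I$. Setting the other variables to zero replaces $\cW$ by the subgroup $\cW_I$ generated by $I$ in both sums. The resulting quotient is a Laurent polynomial in $(x_\alpha)_{\alpha \in I}$ for every $\lambda \in X_*(\bT)$, and we let $F(\lambda)$ be its value at the limit. Properties (a) and (b) are immediate, and l'H\^opital's rule shows that $F$ is an exponential polynomial.
\end{proof}

The second lemma is the spherical case of the fundamental parallelepiped bound. It is known (see \cite{Ci, JLLM}), and we recall the standard deformation argument.

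\begin{lemma}
\label{FPP}
If $\sigma$ is unitary, then $|y^\beta| \le q$ for every $\beta \in \Delta_H$.
\end{lemma}

\begin{proof}
Suppose that $\Sigma = \{ \beta \in \Delta_H : |y^\beta| > q \}$ is nonempty. Let $\omega$ be the linear form on $X_*(\bT_H) \otimes \R$ that is $1$ on $\Sigma$, and vanishes on $\Delta_H \setminus \Sigma$ and on the central cocharacters. Put $y_s = y q^{s\omega}$ for $s \ge 0$. Let $Q_1 \subset Q_2$ be the standard parabolic subgroups whose Levi factors $M_1 \subset M_2$ have simple coroots $\{ \beta : |y^\beta| = 1 \}$ and $\Delta_H \setminus \Sigma$. By the Langlands classification, the spherical representation $\sigma_s$ with parameter $y_s$ is the image of the standard intertwining operator
\[
J_s : \Ind_{Q_1}^{H_q} (\pi \otimes |y_s|) \to \Ind_{\overline{Q}_1}^{H_q} (\pi \otimes |y_s|),
\]
where $\pi$ is a tempered spherical representation of $M_1$ that does not depend on $s$.

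Realise these representations on fixed spaces of functions on $K_H$. Then $J_s$ is an operator induced from $M_2$, which is independent of $s$, followed by rank one operators attached to the positive coroots $\gamma$ outside $M_2$. These satisfy $|y_s^\gamma| > q$, so the rank one operators are invertible \cite[\S 3]{Ca}. The kernel of $J_s$ is therefore independent of $s$.

As $\sigma$ is unitary, some $w \in \cW_H$ takes $y$ to $\overline{y}^{-1}$. This $w$ differs from the longest element by an element of the Weyl group of $M_1$, and $\Sigma$ is stable under the opposition involution. Hence $w \omega = -\omega$. Composing $J_s$ with $w$ thus gives an invariant Hermitian form on $\sigma_s$, which we normalise to be $1$ on the spherical vector. On the vectors of the induced representation fixed by any compact open subgroup, this form is continuous in $s$, has constant rank, and is positive semidefinite at $s = 0$. It therefore remains so, and $\sigma_s$ is unitary for all $s \ge 0$. This is impossible, since the Satake parameters of unitary representations are bounded.
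\end{proof}

\subsection{Proof of Proposition \ref{local}}

If the proposition fails, there is a sequence of triples $(q, \chi, \sigma)$ with $q \to \infty$ such that, writing $\ell = \ell_\sigma$,
\begin{equation}
\label{contrary}
\chi(T_\lambda) - \ell(T_\lambda) = o \big( \ell(T_\lambda^* T_\lambda)^{1/2} \big)
\end{equation}
for every fixed dominant $\lambda$. Let $z$ and $y$ be the parameters of $\chi$ and $\sigma$, and let $(F, I)$ and $(F_H, I_H)$ be given by Lemma \ref{limit}. The condition $\chi(T^*) = \overline{\chi(T)}$ implies that $|z^{\lambda^*}| = |z^\lambda|$.

\subsubsection*{Growth rates}
For real dominant $\lambda$, define
\[
J(\lambda) = \max_\mu q^{\rho_H(\mu) - \rho(\lambda)} |y^\mu|,
\]
where $\mu$ runs over the elements of $\cW \lambda$ in the real cone spanned by $X_*(\bT_H)^+$. If there are none we put $J(\lambda) = 0$. We have $J(k\lambda) = J(\lambda)^k$, and $\ell(T_\lambda) \ll J(\lambda)$ for integral $\lambda$ by \eqref{ellformula}. Conversely,
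\begin{equation}
\label{lower}
\text{for each integral dominant $\lambda$ there is $k \ge 1$ with } |\ell(T_{k\lambda})| \gg J(\lambda)^k.
\end{equation}
Indeed, $X_*(\bT_H)$ is a primitive sublattice of $X_*(\bT)$. If $J(\lambda) \ne 0$, then \eqref{ellformula} and Lemma \ref{limit} therefore give
\[
\ell(T_{k\lambda}) / J(\lambda)^k \to \sum_{\mu \, : \, c_\mu \neq 0} c_\mu^k F_H(k\mu), \qquad c_\mu = \lim q^{\rho_H(\mu) - \rho(\lambda)} y^\mu / J(\lambda).
\]
This is an exponential polynomial in $k$. Its value at $k = 0$ is the number of terms, which is positive, so it cannot vanish for all $k \ge 1$. In the same way, there is $k \ge 1$ with $|\chi(T_{k\lambda})| \gg |z^\lambda|^k$.

We claim that
\begin{equation}
\label{variance}
\ell(T_\lambda^* T_\lambda) \ll |z^\lambda|^2.
\end{equation}
Put $\lambda_0 = (\lambda + \lambda^*)/2$, and let $J_0 \ge J(0) = 1$ be the maximum of $J$ on the polytope of real dominant $\mu \le \lambda_0$. By \eqref{product}, $\ell(T_\lambda^* T_\lambda) \ll J_0^2$. Now $\log J_0$ is the largest of the maxima of finitely many linear functions on fixed rational polytopes. It is therefore attained at a rational point $\mu$, which we may take to be constant along the sequence. By \eqref{lower} there is $k \ge 1$ such that $k\mu$ is integral and $|\ell(T_{k\mu})| \gg J_0^k$. As $\mu + \mu^* \le 2\lambda_0$, \eqref{product} also gives $\ell(T_{k\mu}^* T_{k\mu}) \ll J_0^{2k}$. Applying \eqref{contrary} to $k\mu$, we find that
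\[
J_0^k \ll |z^{\mu}|^k + o(J_0^k).
\]
Hence $J_0 \ll |z^\mu| \le |z^{\lambda_0}| = |z^\lambda|$, which proves \eqref{variance}. Equation \eqref{contrary} now becomes
\begin{equation}
\label{match}
\ell(T_\lambda) = \chi(T_\lambda) + o(|z^\lambda|)
\end{equation}
for all dominant $\lambda$. Together with \eqref{lower} and its analogue for $\chi$, this gives $J(\lambda) \asymp |z^\lambda|$.

In particular $J(\lambda)$ is never zero. Finitely many proper subspaces cannot cover the dominant cocharacters, so $\bT_H = \bT$. The coroots of $H_q$ are then a proper subset of those of $G_q$.

\subsubsection*{The case of equal rank}
Let $\cW^H$ be the set of $w \in \cW$ that take the dominant chamber of $G_q$ into that of $H_q$. For $w \in \cW^H$ put
\[
c_w(\lambda) = \lim q^{\rho_H(w\lambda) - \rho(\lambda)} y^{w\lambda} / z^\lambda.
\]
As $J(\lambda) \ll |z^\lambda|$, this is finite and multiplicative on dominant $\lambda$. Either it vanishes at some $\varpi_\alpha$, and so at every regular dominant $\lambda$, or it extends to a homomorphism $X_*(\bT) \to \C^\times$. Call $w$ \emph{leading} in the second case. Dividing \eqref{match} by $z^\lambda$ and using \eqref{ellformula}, we obtain
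\[
F(\lambda) = \sum_{w \text{ leading}} c_w(\lambda) F_H(w\lambda)
\]
for regular dominant $\lambda$. Both sides are exponential polynomials, so the identity holds on all of $X_*(\bT)$. Taking $\lambda = 0$ shows that there is exactly one leading $w$. After conjugating $H_q$ we may assume that $w = 1$, so that the positive coroots of $H_q$ are positive for $G_q$. We then have
\begin{equation}
\label{rigid}
F(\lambda) = c_1(\lambda) F_H(\lambda), \qquad |y^\lambda| \asymp |z^\lambda| q^{\rho(\lambda) - \rho_H(\lambda)} \qquad (\lambda \in X_*(\bT)).
\end{equation}

For $\beta \in \Delta_H$, the second relation reads $|y^\beta| \asymp |z^\beta| q^{\rho(\beta) - 1}$, where $\rho(\beta)$ is the height of $\beta$ with respect to $\Delta$. It follows that $I_H = \Delta_H \cap I$. If there were $\alpha \in I \setminus I_H$, Lemma \ref{limit} would give $F(-\varpi_\alpha) = 0$ and $F_H(-\varpi_\alpha) = 1$, contradicting \eqref{rigid}. Thus $I \subset \Delta_H$.

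Suppose that $\beta \in \Delta_H \setminus \Delta$. Then $\rho(\beta) \ge 2$, and Lemma \ref{FPP} gives $|z^\beta| \ll 1$. Therefore $\beta$ is a sum of two or more elements of $I \subset \Delta_H$, which is impossible for a simple coroot of $H_q$.

We conclude that $\Delta_H$ is a proper subset of $\Delta$. If $\alpha \in \Delta \setminus \Delta_H$, then $\varpi_\alpha$ is a central cocharacter of $H_q$, and $|y^{\varpi_\alpha}| = 1$ because $\sigma$ is unitary. On the other hand, \eqref{rigid} gives $|y^{\varpi_\alpha}| \gg q^{\rho(\varpi_\alpha)} \to \infty$. This contradiction proves Proposition \ref{local}. \qed

\section{Oscillatory integrals}
\label{oscillatory}

It remains to prove Propositions \ref{beams} and \ref{transversal}. We return to the notation of Sections \ref{notation} and \ref{restriction}, and begin with a local form of Schur orthogonality.

\begin{lemma}
\label{Schur}
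If $f \in L^2(G)$ is supported in a fixed compact set, then $\| \pi_\nu(f) \| \ll t^{-d/2} \| f \|_2$. Consequently, $\| \cP_\nu F \|_{L^2(U)} \ll t^{-d/2} \| F \|_2$.
\end{lemma}

\begin{proof}
For unit vectors $F_1$ and $F_2$, put $h(\nu') = \langle \pi_{\nu'}(f) F_1, F_2 \rangle$. This is the Fourier transform of a measure supported in a fixed compact subset of $\ga$, so $h = h * \phi$ for a fixed Schwartz function $\phi$. Also $h \ll \| f \|_2$ on $\ga^*$. Harish-Chandra's Plancherel theorem gives $\int |h(\nu')|^2 |\mathbf{c}(\nu')|^{-2} d\nu' \ll \| f \|_2^2$, and $|\mathbf{c}(\nu')|^{-2} \gg t^d$ for $\| \nu' - \nu \| \le ct$ because $\nu \in \cC$. Applying Cauchy--Schwarz on this ball, and the decay of $\phi$ outside it, gives $h(\nu) \ll t^{-d/2} \| f \|_2$. The second statement follows by duality.
\end{proof}

The phase of the Poisson transform is $t \Phi$, where $\Phi(y,\xi) = \nu(A(y,\xi))/t$. Let $H \in \ga$ correspond to $\nu/t$ under the Killing form, so that $H$ lies in a compact set of regular elements. The differential of $g \mapsto A(go)$ at the identity is the orthogonal projection onto $\ga$. For $y = nao$ and $Z \in \gk$, we therefore have
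\[
\frac{d}{ds} \Phi(y, \exp(sZ) \xi_0) \Big|_{s=0} = - \langle \Ad(na)^{-1} Z, H \rangle = - \langle Z, \Ad(n) H - H \rangle.
\]
As $H$ is regular, $n \mapsto \Ad(n)H - H$ is a diffeomorphism from $N$ to $\gn$, and the Killing form identifies $\gn$ with the cotangent space of $K/M$ at $\xi_0$. Thus
\begin{equation}
\label{gradient}
\nabla_\xi \Phi(y,\xi_0) = \Theta(n(y)),
\end{equation}
where $\Theta$ is a diffeomorphism with $\Theta(1) = 0$ that depends smoothly on $H$.

\subsection{Proof of Proposition \ref{beams}}

We use the standard beam along a flat, as in \cite{Ma4}. Let $v \ge 0$ be an $L^2$-normalised bump function on $K/M$, obtained by scaling a fixed bump to the ball of radius $c t^{-1/2}$ about $\xi_0$. Put $w_0 = \cP_\nu v$. Let $b \ge 0$ be a smooth $K$-biinvariant function on $G$ that is supported in the unit ball of $S$, equals $1$ near $K$, and satisfies $b(g) = b(g^{-1})$.

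By \eqref{gradient}, in coordinates $\xi = t^{-1/2} \zeta$ centred at $\xi_0$ we have
\[
t \Phi(y,\xi) = t \Phi(y,\xi_0) + t^{1/2} \Theta(n(y)) \cdot \zeta + O(|\zeta|^2)
\]
for bounded $y$, where the error has bounded derivatives in $\zeta$. Integration by parts gives $w_0(y) \ll_j t^{-j}$ when $\| n(y) - 1 \| \ge t^{-1/3}$. If $\| n(y) - 1 \| \le t^{-1/2}$ and $c$ is small, the phase is nearly constant on the support of $v$, and so $|w_0(y)| \gg t^{-d/4}$. Hence
\[
\kappa := \int_G b |w_0|^2 \gg t^{-d}.
\]
We define $w = \kappa^{-1} b w_0$, which satisfies (b).

The matrix coefficient of $\psi$ under right translation is the spherical function $\langle 1, \pi_\nu(g) 1 \rangle$, and $\pi_\nu$ is irreducible. There is therefore a conjugate-linear $G$-equivariant isometry $\iota$ from $L^2(K/M)$ onto the representation generated by $\psi$, with $\iota(1) = \psi$. Put $\Psi = \iota(v)$. This is a normalised Hecke eigenfunction. We have $w_0(h^{-1} o) = \langle \pi_\nu(h) v, 1 \rangle$, and so
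\[
\cT \Psi_x(go) = \kappa^{-1} \int_G \Psi(xgh) b(h) w_0(h^{-1}o) dh = \iota(v')(xg),
\]
where
\[
v' = \kappa^{-1} \int_G b(h) \overline{\langle \pi_\nu(h) v, 1 \rangle} \pi_\nu(h) v \, dh.
\]
The vector $v'$ is $K$-invariant and $\langle v', 1 \rangle = 1$. Thus $v' = 1$, which proves (a).

By expanding in a Fourier series in $y$, we may write $b(g^{-1}y) = \sum_j \alpha_j(y) \beta_j(g)$ on $U \times \Omega$, with $|\beta_j| \le 1$ and $\sum \| \alpha_j \|_\infty \ll 1$. For $f \in L^2(\Omega)$ we then have
\begin{equation}
\label{separate}
\cT f = \sum_j \alpha_j \cP_\nu F_j \quad \text{on } U, \qquad F_j = \kappa^{-1} \pi_\nu(\beta_j f) v.
\end{equation}
Lemma \ref{Schur} gives $\| F_j \|_2 \ll t^{d/2} \| f \|_2$, and then $\| \cP_\nu F_j \|_{L^2(U)} \ll \| f \|_2$. Each $\cP_\nu F_j$ is a joint eigenfunction with parameter $\nu$, so (c) follows from the definition of $B_p(Y,\nu)$. \qed

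\subsection{Proof of Proposition \ref{transversal}}

At the cost of a factor $\epsilon^{-C}$, we may assume that $f$ is supported within $c\epsilon$ of a point $g_0$ with $\tau(g_0) \ge \epsilon$. By Proposition \ref{beams}(b), $\cT f(y)$ is negligible for $y \in Y$ outside the set
\[
Y' = \{ y \in Y : \| n_{g_0}(y) - 1 \| \le \epsilon/2 \}.
\]
Cover $Y'$ by $\epsilon^{-C}$ balls in $\widetilde Y$ of radius $c\epsilon$ with centres in $Y'$. Let $y_0$ be one of the centres, and let $a \ge 0$ be a bump function adapted to its ball. In \eqref{separate}, the function $\pi_\nu(g_0)^{-1} F_j$ is supported within $O(c\epsilon)$ of $\xi_0$, and $\| F_j \|_2 \ll t^{d/2} \| f \|_2$. It therefore suffices to prove that
\begin{equation}
\label{Hormander}
\int_{\widetilde Y} a(y) | \cP_\nu F(g_0^{-1} y) |^2 dy \ll \epsilon^{-C} t^{-d} \| F \|_2^2
\end{equation}
for all $F$ with this support. We follow H\"ormander's argument for nondegenerate phases.

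Put $\phi(y,\xi) = \Phi(g_0^{-1}y, \xi)$. As $y_0 \in Y'$ and $\tau(g_0) \ge \epsilon$, we have $\| \wedge^d Dn_{g_0}(y_0) \| \ge \epsilon/2$. By \eqref{gradient}, the mixed Hessian $\nabla_y \nabla_\xi \phi(y_0,\xi_0)$ has rank $d$, and its $d$ singular values are all $\gg \epsilon$. The Hessian varies by $O(c\epsilon)$ on the supports of $a$ and $F$. If $c$ is small, it follows that
\[
\| \nabla_y ( \phi(y,\xi) - \phi(y,\xi') ) \| \gg \epsilon \dist(\xi,\xi')
\]
there, while all derivatives in $y$ of this difference are $O(\dist(\xi,\xi'))$. Expand the square in \eqref{Hormander} and integrate by parts $d+1$ times in $y$. We obtain a quadratic form in $F$ whose kernel is
\[
\ll \epsilon^{-C} (1 + t \dist(\xi,\xi'))^{-d-1}.
\]
As $\dim K/M = d$, Schur's test gives \eqref{Hormander}. \qed

\end{document}
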